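\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,tcolorbox,enumitem,microtype,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\cU}{\mathcal U}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\vol}{\mathsf{vol}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\gain}{\mathsf{gain}}
\newcommand{\Pack}{\textsc{Pack}}
\setlist{itemsep=1pt,topsep=3pt}

\title{Region Intersection Graphs Admit an Almost-Polynomial-Time\\ Approximation Scheme for Independent Set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
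\maketitle

\begin{abstract}
Given connected subgraphs of a $K_t$-minor-free graph, of total size $N$, we find a $(1-\eps)$-approximate largest subfamily of pairwise disjoint subgraphs in randomized time $N^{(\log\log N)^{O(1)}}$, for fixed $t$ and $\eps$. This is the independent set problem in region intersection graphs, the main source of dense induced-minor-free graphs. For planar hosts, and hence for arbitrary curves and polygons, we also allow weights. Previous schemes have an exponent polynomial in $\log N$, and an exponent polynomial in $\log\log N$ was known for axis-parallel rectangles. The key ideas are a separator theorem in which every star has its own price, and an entropy term that lets the algorithm learn which stars should be cheap.
\end{abstract}

\paragraph{AI Disclosure.} The proofs and the text of this paper were produced by an AI system.

\section{Introduction}

Separator theorems are valued largely for the algorithms they give. The classical example is \textsc{Maximum Independent Set}. Lipton and Tarjan~\cite{LT80} derived a polynomial-time approximation scheme (PTAS) for planar graphs from their separator theorem, and the theorem of Alon, Seymour, and Thomas~\cite{AST90} extends this scheme to minor-free graphs.

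\paragraph{Region intersection graphs.} A \emph{region} of a \emph{host} graph is a vertex set inducing a connected subgraph. A \emph{packing} is a family of pairwise disjoint regions, that is, an independent set in their \emph{region intersection graph}. Planar hosts give exactly the string graphs, the intersection graphs of curves or polygons in the plane. If the host is $K_t$-minor-free, then the intersection graph excludes the $1$-subdivision of $K_t$ as an induced minor~\cite{Lee17}. Not every induced-minor-free class arises in this way~\cite{BH25}.

These graphs can be dense, so their separators are measured differently. They have balanced separators of size $O(\sqrt m)$, where $m$ is the number of edges~\cite{Lee17,DRSW26}. They also have separators made of few stars.

\begin{theorem}[Filtser--Karol--Le--Lehner~\cite{FKLL26}]
Every $n$-vertex graph excluding an $h$-vertex induced minor has a balanced separator consisting of $O(h\sqrt{n\log n})$ stars.
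\end{theorem}

A star is useful to an algorithm because its closed neighborhood, however large, is named by $\log n$ bits. Guessing separators with short descriptions also underlies the best known approximation schemes.

\begin{theorem}[\cite{AHW19,PLW20,BC26}]\label{thm:qptas}
For fixed $\eps>0$, a $(1-\eps)$-approximate maximum weight independent set can be found in time $N^{(\log N)^{O(1)}}$, where $N$ is the input size, for polygons, for regions of a planar graph, and for graphs excluding a fixed induced minor.
\end{theorem}

The three parts are due to Adamaszek, Har-Peled, and Wiese; to Pilipczuk, van Leeuwen, and Wiese; and to Bonnet and Chang. Whether a PTAS exists is open in each case. In polynomial time, Fox and Pach~\cite{FP11} obtained the ratio $n^\eps$ for $n$ curves of which any two cross a bounded number of times.

There is a natural obstacle to improving Theorem~\ref{thm:qptas}. A recursion with $\log N$ levels may lose only an $\eps/\log N$ fraction of the optimum per level. A separator this accurate has about $\log N$ pieces, each named by $\log N$ bits, so merely listing the separators takes time $N^{\log N}$. Chuzhoy and Ene passed this obstacle for one special shape.

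\begin{theorem}[Chuzhoy--Ene~\cite{CE16}]
A $(1-\eps)$-approximate maximum independent set of $N$ axis-parallel rectangles can be found in time $N^{O((\log\log N/\eps)^4)}$.
\end{theorem}

Their algorithm chooses separators from small coordinate grids, which it computes with an approximation algorithm for rectangles. Neither tool is available for general regions.

\subsection{Our results}

Our main result reaches an exponent polynomial in $\log\log N$ over every minor-free host.

\begin{theorem}\label{thm:main}
Fix $t$ and $\eps>0$. Given a $K_t$-minor-free graph and a family of regions, of total size $N$, one can find with high probability a packing of size at least $(1-\eps)\OPT$ in time $N^{O_{t,\eps}((\log\log N)^{21})}$.
\end{theorem}

We derive it from a weighted version for planar hosts.

\begin{theorem}\label{thm:planar}
Given a planar graph and a family of regions with nonnegative weights, of total size $N$, and $\eps\ge1/\log N$, one can find with high probability a packing of weight at least $(1-\eps)\OPT$ in time $N^{O((\log\log N)^{21}/\eps)}$.
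\end{theorem}

We have not optimized the exponent $21$. We do not obtain a PTAS. Unlike the algorithm of~\cite{BC26}, ours needs the host as input and does not cover all induced-minor-free graphs, and Theorem~\ref{thm:main} is unweighted. Section~\ref{sec:app} gives applications to polygons, scattered sets, and induced matchings.

\section{Proof Overview}

We outline the proof of Theorem~\ref{thm:planar}, where the regions can be taken to be curves. We keep separators with about $\log N$ pieces, but make a typical piece cost only $(\log\log N)^{O(1)}$ bits.

\paragraph{Prices.} Suppose that we hold a vector $\pi$ that predicts a fractional solution $y$. After sorting the curves randomly according to $\pi$, a curve $v$ sampled from $y$ can be named by its rank. This takes about $\log(y_v/\pi_v)$ bits, plus a term for its location. Different curves therefore have very different prices. Section~\ref{sec:sep} proves a separator theorem for this setting. The fraction of the solution that is cut is roughly the \emph{average} price divided by the number of bits that we may guess.

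\paragraph{Learning the prices.} We add a small entropy term to the objective and build the output as an average of many solutions, using the average so far as $\pi$. The gradient of the entropy gives each curve a bonus proportional to $\log(1/\pi_v)$. This bonus pays for the loss caused by expensive curves. It is part of the value of the output, so it is not lost. The total entropy is only $O(\log N)$ per curve, and we give it up once, at the very end.

\paragraph{Halving the scales.} Each call splits its range of scales in the middle. It solves every cheaply described cell of the middle scale, and makes one more call to merge the results. The recursion has depth $O(\log\log N)$. To permit merging, we carry along a set of \emph{fences} such that every area meeting few fences is already solved. This is done in Section~\ref{sec:alg}.

\paragraph{Minor-free hosts.} Section~\ref{sec:minor} groups an optimal packing into clusters of bounded size that do not touch. Such clusters can be projected to the surfaces of the Robertson--Seymour decomposition.

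\paragraph{Borrowed ideas.} Cutting along a random sample of the optimum comes from~\cite{AHW19}, and $\log\log N$ levels of precision appear in~\cite{CE16}. Our tiles are analogous to the corridors of~\cite{AHW19} and to the Voronoi branching points of Marx and Pilipczuk~\cite{MP22}, and we sample them in the manner of Clarkson and Shor~\cite{CS89}. The extremal cycle argument follows~\cite{AST94}. Naming a sample by its rank is a form of correlated sampling~\cite{HJMR10}, entropy as a potential is familiar from correlation rounding~\cite{BRS11}, and our averaging loop is a form of continuous greedy~\cite{CCPV11}.

\section{Separators with Short Descriptions}\label{sec:sep}

\paragraph{Setting things up.} In this section and the next, $\Gamma$ is a simple plane triangulation with at most $n$ vertices and maximum degree $O(1)$. We assume that $n$ exceeds a large absolute constant and put $L=\lceil\log_2 n\rceil$. We fix a rooted spanning tree $T$, and a family $\cS$ of at most $n$ paths called \emph{strings}. A \emph{basic path} is a subpath of a string or of $T$, possibly a single vertex. There are at most $n^4$ basic paths. A \emph{segment} on a family of basic paths is a subpath of one of them, a subpath of $T$, or a single edge.

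\subsection{Tiles}

Let $Y$ be a family of pairwise disjoint basic paths, called \emph{sites}, one of which contains the root. The \emph{spoke} of a vertex is its path in $T$ towards the root, up to the first vertex on a site. The sites and spokes form a spanning forest $F_Y$ with one tree for each site.

Let $D_Y$ be the graph on the triangles of $\Gamma$ in which two triangles are adjacent if they share an edge outside $F_Y$. It is dual to the graph obtained by contracting $F_Y$, so it is connected and has $|Y|$ faces. A \emph{fork} is a triangle of degree $3$ in the $2$-core of $D_Y$. If $|Y|\ge3$, there are $2|Y|-4$ forks. Each component of $D_Y$ minus the forks is then a tree joined to the forks by exactly two edges. We call it a \emph{strip}.

\begin{lemma}\label{lem:tiles}
There are $O(|Y|)$ connected vertex sets, called \emph{tiles}, with the following properties.
\begin{enumerate}[label=(\roman*)]
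\item Every fork and every strip lies in a tile. If $|Y|\le2$, the only tile is $V(\Gamma)$.
\item A tile contains at most $12$ sites and avoids the others. It is one of $O(1)$ sets that can be computed from these sites and the root site.
\item With each vertex, a tile contains its spoke and the site where the spoke ends. It has a canonical spanning tree in which every path consists of $O(1)$ segments on its sites.
\end{enumerate}
\end{lemma}
\begin{proof}
Assume $|Y|\ge3$. An edge $e\notin F_Y$ of a triangle $\Delta$ gives a bridge of $D_Y$ exactly when both its ends lie in the tree of one site $P$. In that case $e$ closes a cycle with this tree. The part of $D_Y$ beyond the bridge has a cycle exactly when the side of this cycle away from $\Delta$ contains a site other than $P$. Thus $\Delta$ is a fork if and only if its edges are outside $F_Y$ and each bridge among them has such a site beyond it.

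For each bridge at a fork, let its \emph{marker} $Q$ be such a site that comes closest to the root in $T$. If $Q$ is not the root site, follow $T$ from a highest vertex of $Q$ to the next site, and call this path the \emph{link} of $Q$. The link ends at $P$. Indeed, any other site at its end would also lie beyond the bridge, and would come closer to the root.

The tile of a fork consists of its vertices, their spokes and sites, and its markers other than the root site, with their links. The tile of a strip consists of the tiles of its two forks, and the vertices of the strip with their spokes. The triangles of a strip glue to a polygon with no inner vertex and with just two boundary edges outside $F_Y$. So each of its vertices shares a tree with a vertex of one of its forks. Hence a tile is a connected union of at most $12$ subtrees of $F_Y$, each containing its site. Joining these subtrees by $O(1)$ edges gives (iii).

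Let $Y'$ consist of the root site and the sites in the tile. Vertices of the tile have the same spokes for $Y'$ as for $Y$. By the criterion above, the forks in question are forks for $Y'$. The strip is still a tree joined to them by two edges, so it is a strip for $Y'$. Since $Y'$ has $O(1)$ forks, strips, and choices of markers, (ii) follows.
\end{proof}

\subsection{Priced separators}

In the next theorem, the cycle may run along a path at its price, or cut it at its mass. Running along a string deletes its whole star in the intersection graph.

\begin{theorem}\label{thm:priced}
Let $\Lambda\ge2$ and $\ell_0=\Lambda\log^2\Lambda$. Let $\cX$ be a family of pairwise disjoint basic paths with prices $1\le c(P)\le\Lambda$ and masses $m(P)\ge0$, where $\sum_P m(P)c(P)\le2\Lambda^2$. For all nonnegative vertex weights, there are $\cU\subseteq\cX$ and a cycle $\gamma$ with at most $2/3$ of the weight strictly on each side, such that:
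\begin{enumerate}[label=(\alph*)]
\item $\cU$ has total price $O(\ell_0)$, and the members of $\cX\setminus\cU$ meeting $\gamma$ have total mass $O(\ell_0)$;
\item given $\cU$, the cycle and a partition of it into $O(\ell_0)$ segments on $\cU$ can be decoded in polynomial time from $O(\ell_0\log\ell_0+L)$ bits.
\end{enumerate}
\end{theorem}

The proof has three steps.

\paragraph{Step 1: sampling.} If no member contains the root, add the root as a member of price $1$ and mass $0$. Let $Y$ contain the member through the root, and every other $P$ independently with probability $p(P)=\min\{1,m(P)/c(P)\}$. Then $\sum p(P)\le2\Lambda^2$ and $\mathbb E\sum_{P\in Y}c(P)^2\le3\Lambda^2$.

Consider a family $Y'$ of at most $13$ members including the root site, and one of the $O(1)$ sets computed from it in Lemma~\ref{lem:tiles}(ii). Suppose that the members outside $Y'$ meeting this set have total probability at least $\nu_0$. The probability that $Y'\subseteq Y$ and none of these members is sampled is at most $e^{-\nu_0}\Pr[Y'\subseteq Y]$. The sum over all choices is $O(e^{-\nu_0}(2+2\Lambda^2)^{13})$, which is below $1/2$ for some $\nu_0=O(\log\Lambda)$. So we can fix $Y$ such that, after resetting $m(P)=c(P)$ for $P\in Y$,
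\begin{equation}\label{eq:sample}
\#\text{tiles}+\sum_{P\in\cX}m(P)c(P)=O(\Lambda^2),\qquad
\sum_{P\text{ meets }W}\frac{m(P)}{c(P)}\le\nu\quad\text{for every tile }W,
\end{equation}
where $1\le\nu=O(\log\Lambda)$.

\paragraph{Step 2: crossing a board.} A \emph{board} is a vertex set $Q$ with subsets $A_0,A_1,B_0,B_1$ such that, for every red--blue coloring of $Q$, the graph $\Gamma[Q]$ has a red $A_0$--$A_1$ path or a blue $B_0$--$B_1$ path.

The \emph{$j$-pieces} of $Q$ are the tiles meeting $Q$, and the members of price at most $2^j$ meeting one of these tiles. The \emph{$j$-area} of $Q$ is the number of these tiles plus the sum of $m(P)c(P)$ over these members. A \emph{chain} is a sequence of $j$-pieces in which consecutive ones intersect. Its \emph{$j$-cost} is the sum of three terms: the number of its tiles, the price of its members, and the mass of the members of price at most $2^j$ meeting its tiles. In the last term each member is counted once. The cost is subadditive under concatenation. A \emph{crossing} is a chain from $A_0$ to $A_1$ or from $B_0$ to $B_1$.

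\begin{claim}\label{clm:board}
Every board of $j$-area at most $4^j$ has a crossing of $j$-cost at most $D_j=20\nu(j+1)2^j$.
\end{claim}
\begin{proof}
By \eqref{eq:sample}, a single piece costs at most $\delta=2\nu2^j$. If $j=0$, one tile contains $Q$ and is a crossing.

Let $j\ge1$ and suppose that the claim fails. For $x\in Q$, let $\varphi(x)$ be the least cost of a chain from $A_0$ to $x$, capped at $D_j$. Define $\varphi'$ likewise from $B_0$. Then $\varphi\le\delta$ on $A_0$ and $\varphi=D_j$ on $A_1$. The values of $\varphi$ differ by at most $\delta$ on a tile, and by at most $3\delta$ on two tiles meeting a common member of price at most $2^j$. Hence the sets
\[
Q^-=\{\varphi\le D_j/2-2\delta\},\qquad Q^+=\{\varphi\ge D_j/2+2\delta\}
\]
have no common $j$-piece, and one of them has at most half the $j$-area.

Both sets are boards. For $Q^-$, keep $A_0$, replace $A_1$ by the vertices of $Q^-$ with a neighbor in $Q\setminus Q^-$, and intersect $B_0,B_1$ with $Q^-$. To check the board property, color $Q\setminus Q^-$ red. The set $Q^+$ is symmetric. In both cases, every chain between the new $A$-sides costs more than $D_j/2-4\delta$.

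Halve the chosen board in the same way using $\varphi'$. We obtain a board $Q'$ of $j$-area at most $4^{j-1}$ whose crossings all have $j$-cost above $D_j/2-4\delta=D_{j-1}+\delta$. By induction, $Q'$ has a crossing of $(j-1)$-cost at most $D_{j-1}$. The $j$-pieces of $Q'$ with price above $2^{j-1}$ have total mass at most $4^{j-1}/2^{j-1}\le\delta$. So this crossing has $j$-cost at most $D_{j-1}+\delta$, a contradiction.
\end{proof}

\paragraph{Step 3: an extremal polygon.} Fix $j$ with $\Lambda\le2^j=O(\Lambda)$ such that $V(\Gamma)$ has $j$-area at most $4^j$. Then $D_j=O(\ell_0)$. A chain of $r$ pieces and two vertices in its end pieces determine a canonical path of $O(r)$ segments: follow the spanning trees of the pieces, change pieces at their first common vertices, and shortcut so that each segment contributes at most one subpath. A \emph{side} is a single edge or a subpath of such a path for a chain of cost at most $D_j$. A \emph{polygon} is a cycle consisting of at most $24$ sides.

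Choose a polygon $\gamma$ and a closed disk bounded by it such that at most $2/3$ of the weight lies outside the disk. Subject to this, let the disk have as few triangles as possible. The complement of one triangle shows that a choice exists. Suppose that the interior has more than $2/3$ of the weight. We find a path through the disk that splits it into two smaller disks bounded by polygons. One of them has more than $1/3$ of the weight, contradicting minimality.

If $\gamma$ has fewer than $24$ edges, take a triangle of the disk on an edge of $\gamma$. One or both of its other edges form the required path.

Otherwise, split sides until there are exactly $24$, and group them into consecutive paths $W_1,\dots,W_4$ of six sides each. Call a vertex of the disk \emph{shallow} if one of its tiles meets $\gamma$, or meets a member that meets $\gamma$. From a shallow vertex, follow the corresponding chain of at most two pieces until it first reaches $\gamma$. This \emph{escape path} is a side or a single vertex. Label the vertex by an index $i$ such that the path ends in $W_i$.

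Let $Q$ be the set of remaining vertices of the disk. All its pieces lie in the open disk. If an edge of the disk joins labels $1$ and $3$, or $2$ and $4$, extend it by the two escape paths. Otherwise, let $A_0,A_1,B_0,B_1$ be the vertices of $Q$ with a neighbor labeled $1,3,2,4$, respectively. Color labels $1,3$ red and labels $2,4$ blue. The Hex lemma for triangulated disks then shows that $Q$ is a board. Take the path of the crossing from Claim~\ref{clm:board}, and extend it by two edges and two escape paths.

In either case, shortcutting gives a path of at most five sides through the open disk, joining $W_1$ to $W_3$ or $W_2$ to $W_4$. Each of the two new cycles has at most $18+5$ sides, as required. Thus $\gamma$ is balanced.

Cover $\gamma$ by the chains of its sides, using one tile for a side that is a single edge. Let $\cU$ consist of the root site, the members in these chains, and the sites in their tiles. Sites have mass equal to their price, so the bound on the costs gives (a). Each of the $O(\ell_0)$ pieces is specified by $O(1)$ pointers into $\cU$ and $O(1)$ further bits. Each side needs four further vertices. This gives (b) and proves Theorem~\ref{thm:priced}.\qed

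\subsection{Divisions}

For $y\in[0,1]^{\cS}$, the \emph{strings of $y$} are those in its support, and its \emph{weight} is $|y|=\sum_v y_v$. A \emph{restriction} of $y$ sets some coordinates to zero. We write $y[U]$ for the restriction to the strings contained in a vertex set $U$. The \emph{clusters} of $y$ are the components of the intersection graph of its strings. We call $y$ \emph{$s$-fine} if every cluster has weight at most $s$.

A \emph{zone} is a set of triangles. A path is \emph{inside} a zone $R$ if all triangles at its vertices belong to $R$, and it \emph{touches} $R$ if at least one does. We write $y[R]$ for the restriction to the strings inside $R$.

A \emph{map} is a partition of the triangles into zones called \emph{districts}, together with pairwise disjoint basic paths called \emph{fences}. We require that both ends of every edge between two districts lie on fences. We also require that such an edge, if incident with an inner vertex of a fence, is an edge of that fence. Consequently:
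\begin{itemize}
\item if a path is a fence or avoids all fences, the triangles along its left lie in one district, and so do those along its right;
\item every fence touches $O(1)$ districts;
\item every component of $\Gamma$ minus the fences is inside one district.
\end{itemize}

\begin{lemma}\label{lem:division}
Let $y$ be $\tau$-fine. Let $\cT$ be a family of pairwise disjoint basic paths that avoid the strings of $y$. Give each of them weight $\tau$, and let $|y|+\tau|\cT|\le S$. If $0<\zeta<1$ and $\sigma\zeta^2\ge2L^6\tau$, then there is a map with $O(SL^4/(\zeta\sigma))$ fences such that the strings of $y$ and members of $\cT$
\begin{enumerate}[label=(\alph*)]
\item inside any one district have total weight at most $\sigma$;
\item meeting a fence have total weight at most $\zeta S$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $q=\lceil L^4/\zeta^2\rceil$ and $w=\sigma/(qL^2)\ge\tau$. Choose each member of $\cT$ with probability $\tau/w$. From each cluster choose at most one string, taking $v$ with probability $y_v/w$. These choices are independent. Add the root if necessary, and call the resulting family $Y$. Only $n^{O(1)}$ sets can be tiles, and a tile meets at most $12$ sites. By the Markov and Chernoff bounds, we can fix $Y$ with $|Y|\le1+4S/w$ such that each tile meets weight $O(wL)$.

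Suppressing the nodes of degree two in the $2$-core of $D_Y$ gives a cubic plane multigraph on the $O(S/w)$ forks. By repeated use of the planar separator theorem~\cite{Fre87}, deleting $O(S/(w\sqrt q))$ of its edges leaves components with at most $q$ forks. For each deleted edge, put into $E_0$ the edge of $\Gamma$ that it crosses at one of its end forks. If there are no forks, let $E_0=\varnothing$. The districts are the components of $D_Y$ after deleting the edges dual to $E_0$. Each is covered by $O(q)$ tiles, which gives (a).

Let $\Sigma$ consist of the spokes of the ends of edges in $E_0$, and the sites where they end. An edge $e\in F_Y$ outside $\Sigma$ splits its tree into two parts, one of which contains no end of an edge of $E_0$. The edges leaving this part form a union of dual cycles. So the two triangles at $e$ are joined across edges outside $F_Y\cup E_0$. Hence all edges between districts lie in $\Sigma\cup E_0$.

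The forest $\Sigma$ is a union of $O(|E_0|)$ spokes and sites. Call their ends and the vertices of degree at least three \emph{special}. The fences are the special vertices and the components left after deleting them from $\Sigma$. These are $O(|E_0|)=O(SL^4/(\zeta\sigma))$ basic paths, and they complete a map. They are covered by $|E_0|$ tiles, so they meet weight $O(SL/\sqrt q)\le\zeta S$.
\end{proof}

\section{An Approximation Scheme for Planar Hosts}\label{sec:alg}

In this section we prove Theorem~\ref{thm:planar}. We will use the parameters
\begin{gather*}
g=\lceil\log_2L\rceil,\quad \theta=\frac{\eps}{g^5L},\quad \Lambda=\frac{g^6}{\theta},\quad \ell=g^2\Lambda,\quad K=\Bigl\lceil\frac{g^{18}}{\eps}\Bigr\rceil,\quad h=3g^3,\quad \kappa=n^{-3g},\\
b_d=2^dg^3,\qquad \mu_d=L^{10(g-d)+1}\qquad(0\le d\le g).
\end{gather*}
Since $\eps\ge1/L$, we have $\log\Lambda=O(g)$ and $\theta\ge L^{-3}$. We write $\ln^+a=\max\{0,\ln a\}$.

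\paragraph{From regions to strings.} Thicken the vertices of the host to disks and its edges to strips. Draw each region as a tree, adding a leg in each of its disks so that any two trees visiting a disk cross there. Tracing around the trees gives simple arcs. Two arcs cross if their regions intersect, and are disjoint otherwise. Losing a factor $1-\eps/2$, round the weights to integers at most $2N/\eps$. Replace an arc of weight $w$ by $w$ disjoint parallel arcs. The instance is now unweighted, and we guess its optimum $\alpha$.

Replace each arc by a \emph{bundle} of $L^6$ disjoint parallel copies, and draw a tight closed \emph{guard} around each bundle. Extend the arrangement to a simple triangulation $\Gamma$ of bounded degree. We can choose $n=N^{O(1)}$, with $n\ge N$, to bound its size. The strings are the copies and the guards, each guard with one edge omitted. Our solutions never use guards. It suffices to find $(1-\eps/2)\alpha L^6$ pairwise disjoint copies, since their bundles come from pairwise disjoint arcs.

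\subsection{Cheap cycles}

Fix $d$, $\tau\ge1$, and $0<S\le2^{b_d}\tau$. Let $p$ be a positive vector indexed by $\cS$ with $|p|\le3S$. A \emph{ranking} is obtained by drawing independent uniform $r_v\in[0,1]$ and sorting the strings by increasing $r_v/p_v$. Draw $2n$ independent rankings.

A cycle is \emph{cheap} if it has a description of at most $g^2\ell$ bits of the following form: the index of a ranking, a list $\cU$ of \emph{named} paths, and the data of Theorem~\ref{thm:priced}(b). A path is named either explicitly, by $O(L)$ bits, or by its rank $i$, by $O(1+\log i)$ bits. There are $n^{O(g^{15}/\eps)}$ cheap cycles. Define
\[
\vol(z)=\sum_v z_v\bigl(b_d+\ln^+(z_v/p_v)\bigr).
\]

\begin{lemma}\label{lem:split}
Let $y$ be $\tau/L^5$-fine. With probability at least $1-2^{-n}$, the following holds for every restriction $z$ of $y$, every zone $F$ with $z[F]=z$, and every $t\ge\tau$.

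Let $\cT$ be any family of pairwise disjoint basic paths that avoid the strings of $z$ and have weights at most $t$. Let the \emph{load} of a zone $R$ be $|z[R]|$ plus the weight of the members of $\cT$ touching $R$. Suppose that $F$ has load $W\le2^{b_0}t$. Then $F$ can be split recursively along cheap cycles, to depth at most $h$, into zones called \emph{leaves} such that:
\begin{enumerate}[label=(\alph*)]
\item every leaf has load at most $Kt$, and their total load is at most $(1+O(g^{-2}))W$;
\item the strings of $z$ inside no leaf have weight at most $O(\theta/g)\vol(z)+W/L^3$;
\item every named path is a string of $z$ or a member of $\cT$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a restriction $z$ and one ranking. Let $\rho=L^5/(2\tau)$. Call $v$ \emph{active} if $r_v\le\rho z_v$. Let $X$ consist of the strings that are the only active string of their cluster. They are pairwise disjoint. Give $v\in X$ the price $c(v)=1+\log_2\operatorname{rank}(v)$. We show that, with probability at least $1/2$,
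\begin{enumerate}[label=(\Roman*)]
\item the total price $c(X)$ is $O(\rho\,\vol(z))$;
\item for all $m\ge1$ and every union $U$ of $m$ basic paths, the strings of $z$ meeting $U$ have weight at most $(4|X_U|+100mL)/\rho$, where $X_U$ is the set of strings of $X$ meeting $U$.
\end{enumerate}

For (I), put $q_v=\min\{1,(\rho p_v/r_v)^2\}$, so that $\mathbb E q_v\le2\rho p_v$. With probability at least $7/8$, we have $\sum q_v\le48\rho S\le2^{2b_d}$. An active $v$ has $q_v\ge\min\{1,(p_v/z_v)^2\}$, and its rank is at most $\sum_u q_u/q_v$. Thus $c(v)=O(b_d+\ln^+(z_v/p_v))$. Markov's inequality now gives (I), failing with further probability at most $1/8$.

For (II), note that $v$ belongs to $X$ with probability at least $\rho z_v/2$. Different clusters are independent and contribute at most one string each. By the Chernoff bound, a given $U$ violates (II) with probability at most $e^{-6mL}$. There are at most $n^{4m}$ choices of $U$.

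There are at most $2^n$ restrictions. Hence, with probability at least $1-2^{-n}$, each of them satisfies (I) and (II) for one of the $2n$ rankings. Assume this.

Consider a zone $R$ of load $W_R>Kt$, and take $X$ for $z[R]$. Apply Theorem~\ref{thm:priced} to $X$ and the members of $\cT$ touching $R$. Give the strings of $X$ equal masses $\Lambda^2/c(X)$. Give the members of $\cT$ price $L$ and mass $\Lambda^2/(LW_R)$ times their weight. For the balance condition, put the weight of each string of $z[R]$ and each of these members on one of its vertices. The resulting cycle is cheap.

At most $O(\ell+\ell c(X)/\Lambda^2)$ strings of $X$ meet the cycle. By (I) and (II), it meets strings of $z[R]$ of weight
\[
O(\ell/\Lambda^2)\vol(z[R])+O(\ell L/\rho)=O(\theta/g^4)\vol(z[R])+O(\tau\ell/L^4).
\]
It meets members of $\cT$ touching $R$ of weight
\[
O(t\ell/L)+O(\ell L/\Lambda^2)W_R=O(g^{-5})W_R.
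\]
Intersect $R$ with the two sides of the cycle. Each part has load at most $3W_R/4$, and together they have load at most $(1+O(g^{-5}))W_R$.

Repeating this for at most $h=3b_0$ levels gives (a). The zones on one level are disjoint, and at most $2W/(Kt)$ of them are split. So the total weight cut is at most $O(h\theta/g^4)\vol(z)+O(h\ell/(KL^4))W$. Since $h\ell/K=O(L/g^2)$, this gives (b).
\end{proof}

A district need not have a short description, but its leaves do.

\begin{lemma}\label{lem:cells}
From the cheap cycles one can list $n^{O(g^{18}/\eps)}$ vertex sets, called \emph{cells}, with the following property. Let $R$ be the intersection of a district $F$ of any map with one side of each of at most $h$ cheap cycles. Suppose that each named path of these cycles is a fence or avoids all fences, and that at most $K$ fences touch $R$. Then the vertices inside $R$ and on no fence form a cell.
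\end{lemma}
\begin{proof}
Record the cycles, the chosen sides, and the fences touching $R$. Let $E_1$ consist of the edges of these fences and of the cycle segments lying on named paths. Let $E_2$ consist of the other edges of the cycles and the edges at the ends of these fences. By the definition of a map, $R$ is a union of faces of the plane graph with edge set $E_1\cup E_2$.

For each of the $O(h\ell+K)$ paths forming $E_1$, record whether its left side and its right side lie in $F$. This decides, for every face incident with an edge of $E_1$, whether it belongs to $R$. Every other face is a face of the graph with edge set $E_2$. All but $O(h\ell+K)$ edges of $E_2$ lie in $T$, so this graph has $O(h\ell+K)$ faces. One more bit for each completes the description of $R$. We used $O(hg^2\ell+KL)=O(g^{18}L/\eps)$ bits.
\end{proof}

\subsection{The recursion}

A vector is \emph{feasible} if it is a convex combination of indicator vectors of families of pairwise disjoint strings. We store it as such a combination, with at most $n+1$ terms. Feasibility is preserved by decreasing coordinates, by averaging, and by adding vectors whose strings lie in disjoint vertex sets. Numbers are kept to $n$ bits of precision, and we ignore the negligible rounding errors.

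Let $\cL$ be a list of feasible vectors, including $0$, and let $\cZ$ be a list of vertex sets. A vector is \emph{$0$-decomposable} if it is coordinatewise at most a member of $\cL$. A vector $y$ is \emph{$(i+1)$-decomposable} if it is $i$-decomposable, or if its strings avoid some $Z\in\cZ$ and $y[C]$ is $i$-decomposable for every component $C$ of $\Gamma-Z$. These properties survive decreasing coordinates.

Consider a sum of increasing functions of the single coordinates. Plain recursion maximizes it, over the $i$-decomposable vectors with strings in a given vertex set, in time $(n|\cZ|)^{i}|\cL|n^{O(1)}$. The maximizer is feasible.

\paragraph{The objective.} Let
\[
\psi(a)=\int_0^a\ln\frac{1+\kappa}{s+\kappa}\,ds,\qquad \Psi(x)=\sum_v\psi(x_v).
\]
On $[0,1]$, the function $\psi$ is concave and $0\le\psi'\le3gL$. An \emph{objective of level $d$} is a function
\[
\Phi(x)=\sum_va_vx_v+(d+1)\theta\Psi(x),\qquad 1\le a_v\le1+3gL(g-d)\theta.
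\]
For a vector $\pi$, we linearize one copy of $\Psi$:
\[
\Phi_\pi(x)=\sum_v\bigl(a_v+\theta\psi'(\pi_v)\bigr)x_v+d\theta\Psi(x).
\]
This is an objective of level $d-1$. Every objective of level $-1,\dots,g$ is increasing and lies between $|x|$ and $(1+\eps/g^2)|x|$.

A call $\Pack(d,\Phi,V,\cL,\cZ,\tau,S)$ receives an objective $\Phi$ of level $d$, a vertex set $V$, two lists, and numbers $\tau\ge1$ and $S\le2^{b_d}\tau$. It returns a feasible vector with strings in $V$. It competes with the following objects, which appear only in the analysis.

\begin{tcolorbox}
A \textbf{witness} for the call is a vector $y$ and a family $\cT$ of pairwise disjoint basic paths, its fences, such that:
\begin{enumerate}
\item the strings of $y$ lie in $V$ and avoid the fences;
\item for every component $C$ of $\Gamma[V]$ minus the fences, $y[C]$ is $h$-decomposable over $(\cL,\cZ)$;
\item for each fence, the components adjacent to it carry total weight at most $\mu_d\tau$;
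\item $y$ is $\tau/L^5$-fine;
\item $|y|+\tau|\cT|\le S$.
\end{enumerate}
\end{tcolorbox}

Two operations preserve these conditions. First, we may shrink $V$, restrict $y$ accordingly, and forget fences that miss the new set. Second, we may \emph{drop} a fence, after deleting all strings in the components adjacent to it. This costs weight at most $\mu_d\tau$, and the merged components carry no weight.

\paragraph{The construction.} The call starts with $\pi=0$ and runs $1/\kappa$ rounds. In each round it puts $p_v=\pi_v+\kappa$, draws the rankings, lists the cheap cycles, and computes a vector $x$ as follows.

\begin{itemize}
\item \textbf{[Case 1: $d=0$].} Enlarge $\cZ$ by the cheap cycles, and by all unions of $V(\Gamma)\setminus V$, at most $h$ cheap cycles, and at most $K$ basic paths. Let $x$ maximize $\Phi_\pi$ over the $(2h+1)$-decomposable vectors with strings in $V$.

\item \textbf{[Case 2: $d\ge1$].} Let $u=2^{b_{d-1}-1}\tau$ and $\tau'=2L^5u$. For each cell $V'$ and each positive multiple $S'\le\min\{2u,2S\}$ of $S/n^2$, make the \emph{lower call}
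\[
\Pack(d-1,\Phi_\pi,V\cap V',\cL,\cZ,\tau,S').
\]
Let $\cL'$ consist of their outputs and $0$, and let $\cZ'$ consist of the cheap cycles. Let $x$ be the output of the \emph{upper call}
\[
\Pack\bigl(d-1,\Phi_\pi,V(\Gamma),\cL',\cZ',\tau',(1+1/g)S\bigr).
\]
\end{itemize}
If $|x|>2S$, scale $x$ down to weight $2S$. The round ends by adding $\kappa x$ to $\pi$. After the last round, the call returns $\pi$, which is the average of the vectors $x$.

The initial call will have $d=g$ and $1\le S\le2n$. Hence $n^{-2g}\le S\le n^2$ in all calls. In particular $\kappa n\le S$, and so $|p|\le3S$, as Lemma~\ref{lem:split} requires.

\subsection{Correctness and running time}

Let $\delta_{-1}=0$ and $\delta_d=2(1+1/g)\delta_{d-1}+\theta b_d$.

\begin{lemma}\label{lem:pack}
Fix a witness $(y,\cT)$ for a call of level $d$. Unless Lemma~\ref{lem:split} fails in some round of the call or its descendants, the output $\bar x$ satisfies $\Phi(\bar x)\ge\Phi(y)-\delta_dS$.
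\end{lemma}
\begin{proof}
We use induction on $d$. Consider one round, and put $\mathsf D=\sum_vy_v\ln^+(y_v/p_v)$, so that $\vol(y)\le b_dS+\mathsf D$. We first show that, before the final scaling,
\begin{equation}\label{eq:round}
\Phi_\pi(x)\ge\Phi_\pi(y)-O(\theta/g)\vol(y)-O(S/L^3)-2(1+1/g)\delta_{d-1}S.
\end{equation}

\paragraph{Case 1.} Apply Lemma~\ref{lem:split} to the whole sphere, with $t=\tau$ and fences of weight $\tau$. At most $K$ fences touch a leaf. Delete these fences, the cycles above the leaf, and $V(\Gamma)\setminus V$. Every remaining component inside the leaf lies in one component of $\Gamma[V]$ minus all fences. By condition 2, the restriction of $y$ to the leaf is $(h+1)$-decomposable over the enlarged list. The sum of these restrictions is thus $(2h+1)$-decomposable. Lemma~\ref{lem:split}(b) gives \eqref{eq:round}.

\paragraph{Case 2: dividing.} Apply Lemma~\ref{lem:division} with $\zeta=1/(\mu_dL^3)$ and $\sigma=L^9\mu_d\tau'$. Its hypothesis holds since $\tau'/\tau\ge2^{g^3}$ and $\mu_d=2^{O(g^2)}$. We obtain a map with $M=O(S/(L^2\tau'))$ \emph{new} fences.

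Delete the strings meeting a new fence, and drop the old fences meeting a new fence. This costs at most $\zeta S+\mu_d\zeta S=O(S/L^3)$. Also discard every district touched by more than $L\sigma/\tau'$ new fences, together with its strings. There are $O(M\tau'/(L\sigma))$ such districts, so this costs $O(S/L^3)$ as well. Call the remaining vector $z$.

Put $t=u/K\ge\tau$. Apply Lemma~\ref{lem:split} in each remaining district $F$. Use the vector $z[F]$, the surviving old fences inside $F$ with weight $\tau$, and the new fences touching $F$ with weight $t$. These paths are pairwise disjoint. The load of $F$ is at most $2L\sigma=2^{O(g^2)}t\le2^{b_0}t$. The loads of all districts sum to at most $S+O(tM)=(1+O(L^{-2}))S$. Altogether, the strings of $y$ that are not in $z[R]$ for any leaf $R$ have weight
\begin{equation}\label{eq:lost}
O(\theta/g)\vol(y)+O(S/L^3).
\end{equation}

\paragraph{Case 2: the lower calls.} A leaf $R$ has load at most $u$, so at most $K$ new fences touch it. By Lemma~\ref{lem:cells}, it gives a cell $V_R$. Ignore leaves with $z[R]=0$; at most $n$ leaves remain. The vector $z[R]$ and the surviving old fences meeting $V\cap V_R$ form a witness for the lower call on $V_R$. Its size parameter $S_R$ is the quantity in condition 5, rounded up to a multiple of $S/n^2$. By Lemma~\ref{lem:split}(a),
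\[
\sum_RS_R\le(1+O(g^{-2}))S+S/n\le(1+1/g)S.
\]
By induction, the output $x_R$ satisfies $\Phi_\pi(x_R)\ge\Phi_\pi(z[R])-\delta_{d-1}S_R$. If $x_R$ has weight above $(1+g^{-2})|z[R]|$, scale it down to this weight. The inequality still holds, since the new weight is at least $\Phi_\pi(z[R])$.

\paragraph{Case 2: the upper call.} We claim that $y'=\sum_Rx_R$ and the new fences form a witness for the upper call.
\begin{enumerate}
\item Cells of leaves avoid the new fences.
\item Each component lies in one district. The splitting of this district shows that the restriction of $y'$ to it is $h$-decomposable over $(\cL',\cZ')$.
\item A fence touches $O(1)$ districts. Each carries weight at most $2\sigma$, and $O(\sigma)\le\mu_{d-1}\tau'$.
\item The cells $V_R$ are disjoint, and $|x_R|\le2u=\tau'/L^5$.
\item $|y'|+\tau'M\le(1+g^{-2})S+O(S/L^2)\le(1+1/g)S$.
\end{enumerate}
By induction, $\Phi_\pi(x)\ge\Phi_\pi(y')-(1+1/g)\delta_{d-1}S$. Since $\Phi_\pi(y')=\sum_R\Phi_\pi(x_R)$, inequality \eqref{eq:round} follows from \eqref{eq:lost}.

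\paragraph{The bonus pays for the loss.} For each string $v$,
\[
y_v\psi'(\pi_v)-\psi(y_v)=\int_0^{y_v}\ln\frac{s+\kappa}{p_v}\,ds
\ge y_v\ln\frac{y_v}{p_v}-y_v
\ge y_v\ln^+\frac{y_v}{p_v}-y_v-p_v.
\]
Thus $\Phi_\pi(y)\ge\Phi(y)+\theta\mathsf D-4\theta S$. The term $\theta\mathsf D$ exceeds the term $O(\theta/g)\mathsf D$ in \eqref{eq:round}. The other errors are $O(\theta b_d/g+\theta)S$. Hence
\[
\Phi_\pi(x)\ge\Phi(y)-(\delta_d-2\theta)S.
\]
This also holds if $x$ is scaled down, because $\Phi(y)\le2S$.

\paragraph{Averaging.} In one round, $\pi_v+\kappa$ at most doubles. So $\Psi(\pi)$ grows by at least $\kappa\sum_vx_v(\psi'(\pi_v)-1)$. Sum this over the rounds for one copy of $\Psi$, and use concavity for the other $d$ copies. We find that $\Phi(\bar x)$ is at least the average of $\Phi_\pi(x)-\theta|x|$ over the rounds. As $|x|\le2S$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:planar}]
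Make the call with $d=g$, all $a_v=1$, $V=V(\Gamma)$, $\cZ=\varnothing$, $\tau=L^5$, and $S=2\alpha L^6$. The list $\cL$ consists of $0$ and the indicator vectors of the bundles. The bundles of an optimal solution form a witness, with their guards as fences. Indeed, this vector is $1$-fine, and each guard is adjacent only to components carrying its own bundle, of weight $L^6=\mu_g\tau$.

We have $\delta_g=O(g\theta b_g)=O(\eps/g)$. By Lemma~\ref{lem:pack}, the output has weight at least $(1-O(\eps/g))\alpha L^6$. One of the families in its convex combination is at least this large.

Every call makes $n^{O(g^{18}/\eps)}$ recursive calls, and the depth is $g$. So there are $n^{O(g^{19}/\eps)}$ calls and rounds. All lists have size $n^{O(g^{18}/\eps)}$, so a round of level $0$ takes time $n^{O(hg^{18}/\eps)}=n^{O(g^{21}/\eps)}$. Each witness used above is fixed before its call draws any randomness. The total failure probability is therefore at most $n^{O(g^{19}/\eps)}2^{-n}$.
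\end{proof}

\section{Minor-Free Hosts}\label{sec:minor}

We now prove Theorem~\ref{thm:main}. In this section $t$ and $\eps$ are fixed, and hidden constants may depend on them, except in the expression $O(\eps)$. Call a running time \emph{fast} if it is $N^{O((\log\log N)^{21})}$.

\subsection{Surfaces}

\begin{lemma}\label{lem:surface}
Fix $k$ and $C$. For a host of Euler genus at most $k$ and regions with weights in $[1,C]$, a packing of weight at least $(1-\eps)\OPT-O(1)$ can be found by a fast algorithm.
\end{lemma}
\begin{proof}
We use induction on $k$. Theorem~\ref{thm:planar} handles the planar components. There are at most $k$ others, by additivity of Euler genus~\cite{MT01}, so we may assume that the host is connected and nonplanar. Take an embedding of minimum Euler genus, extend it to a triangulation, and fix a rooted spanning tree $T$. A \emph{vertical path} joins a vertex to an ancestor in $T$. Let $I$ be an optimal packing.

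Each vertical path defines the set of members of $I$ that it meets. This set system has bounded VC-dimension. Indeed, suppose that $r$ members are shattered. Assign each vertex to the first of these members on its path to the root, if there is one. This gives $r$ disjoint connected sets. Any two of the members are met by a vertical path avoiding the others, so their sets are adjacent. Thus $K_r$ is a minor of a graph on the surface, and $r=O(1)$.

By the $\eps$-net theorem~\cite{HW87}, for every $q\ge2$ there is $Y\subseteq I$ of size $m=O(q\log q)$ such that every vertical path avoiding $Y$ meets weight at most $\OPT/q$. Add the root to $Y$ if no member contains it. As in Section~\ref{sec:sep}, spanning trees of these sets and the spokes form a spanning forest. Contracting it gives an embedded multigraph with at most $m+1$ vertices and faces of length at most three.

An embedded graph with $O(m)$ vertices on a surface other than the sphere has face-width $O(\sqrt m)$~\cite{AH78,MT01}. So this multigraph has a noncontractible closed walk of length $O(\sqrt m)$. Lifting it gives a set $Z$ that contains a noncontractible cycle and is a union of $O(\sqrt m)$ members of $Y$ and vertical paths. It meets weight $O(\sqrt m)(\OPT/q+C)$, which is at most $\eps\OPT/2+O(1)$ for a large constant $q$. Every component outside $Z$ has smaller Euler genus. We try the polynomially many candidates for $Z$ and apply induction with $\eps/2$.
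\end{proof}

\subsection{The decomposition}

We use the Robertson--Seymour decomposition~\cite{RS03}, computable in polynomial time~\cite{DHK05}. There is $k=k(t)$ such that the host has a tree-decomposition with adhesion sets of size at most $k$ and with \emph{$k$-almost-embeddable} torsos. Here a torso is a bag with each of its adhesion sets made into a clique. Being $k$-almost-embeddable means that, after deleting at most $k$ \emph{apices}, the torso is the union of a graph $G_0$ on a surface of Euler genus at most $k$ and at most $k$ disjoint \emph{vortices}. A vortex has a path-decomposition $B_1,\dots,B_m$ of width at most $k$. It meets $G_0$ in vertices $u_i\in B_i$ that appear in order around its own empty disk of the surface. All $k$-almost-embeddable graphs are $K_{t'}$-minor-free for some $t'=t'(k)$~\cite{JW13}.

\paragraph{Footprints.} For a node $z$, form a graph $\Pi_z$ on the surface by subdividing every edge of $G_0$ and adding the path $u_1\cdots u_m$ for each vortex. The \emph{footprint} of a non-apex vertex $v$ of the torso consists of all $u_i$ with $v\in B_i$ and, if $v\in G_0$, of $v$ and the subdivision vertices next to it. It is connected in $\Pi_z$.

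Two footprints intersect exactly when their vertices are equal, are adjacent in the torso, or share a vortex bag. So the intersection graph of the footprints is $K_{t'}$-minor-free. The footprint of a region, or of a family of regions, is the union of the footprints of its vertices in the bag.

\paragraph{The algorithm.} Root the decomposition. Let $V_z$ be the set of vertices that occur in the subtree of $z$ but not in the bag of its parent. We compute, from the leaves up, a packing in $V_z$ of size $\val(z)$. We use constants $C_0\ll C_1\ll C_2$, chosen in this order.

Let $Q$ be a packing in $V_z$. Extend it by the computed packings of all maximal proper descendants $z'$ for which $V_{z'}$ avoids $Q$. Let $\val_z(Q)$ be the size of the result, and put $\gain(Q)=\val_z(Q)-\val_z(\varnothing)$. We take the better of two options.
\begin{itemize}
\item \textbf{[Option 1].} Use the best extension of a packing $Q$ with $|Q|\le C_2$.
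\item \textbf{[Option 2].} A \emph{candidate} is a packing $Q$ in $V_z$ with $|Q|\le C_1$ that avoids the apices of $z$, has positive gain, and has a nonempty connected footprint. We also require that, whenever $Q$ meets $V_y$ for a child $y$, it meets the adhesion set of $y$. Apply Lemma~\ref{lem:surface} to the footprints of the candidates in $\Pi_z$, weighted by their gains. Use the extension of the union of the chosen candidates.
\end{itemize}

Option 1 with $Q=\varnothing$ shows that $\val(z)$ is at least the sum of the values of the children. Consequently $\gain(Q)\le|Q|$. Adhesion sets are cliques of the torso, so candidates with disjoint footprints meet no common $V_y$. Hence they are disjoint and their gains add. Option 2 is therefore valid, and the algorithm is fast.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $I$ be an optimal packing. If $|I|\le C_2$, Option 1 at the root finds it. Otherwise, process the nodes from the leaves up. Mark $z$ if it is the root, or if at least $C_0$ members of $I$ meet $V_z$ and avoid $V_{z'}$ for all marked proper descendants $z'$. At most $k$ of these members leave $V_z$. Those that do not leave are counted for no other marked node. So at most $1+|I|/(C_0-k)$ nodes are marked.

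For each marked $z$, delete the at most $2k$ members that contain an apex of $z$ or a vertex of the adhesion set to its parent. For suitable constants, this deletes at most $\eps|I|$ members. Let $I_z$ consist of the surviving members in $V_z$ that avoid $V_{z'}$ for all marked proper descendants $z'$. These sets partition the surviving members. Let $m(z)$ be the sum of $\val(z')$ over the maximal marked proper descendants. It suffices to prove
\begin{equation}\label{eq:marked}
\val(z)\ge m(z)+(1-O(\eps))|I_z|
\end{equation}
for every marked $z$, since these inequalities telescope.

For every $Q\subseteq I_z$, we have $\val_z(Q)\ge m(z)+|Q|$. So Option 1 gives \eqref{eq:marked} when $|I_z|\le C_2$. Assume otherwise.

Join two members of $I_z$ if their footprints intersect, or if they meet $V_y$ for the same child $y$. Each member that meets the bag has a connected trace in the torso minus its apices. Two such members that meet the same $V_y$ both meet its adhesion set, so their footprints intersect. Thus the members meeting the bag induce a minor of the intersection graph of the footprints. Every other member lies in one $V_y$. Fewer than $C_0$ members of $I_z$ meet any $V_y$, by the marking rule. Our graph is therefore a clique-sum of a $K_{t'}$-minor-free graph and cliques of size below $C_0$, and it excludes $K_{t'+C_0}$ as a minor.

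By repeated use of the separator theorem~\cite{AST90}, deleting $\eps|I_z|$ members leaves components $Q_1,\dots,Q_r$ of size at most a constant $C_1$. Different components meet no common $V_y$, so
\[
\val_z(\varnothing)+\sum_i\gain(Q_i)\ge m(z)+(1-\eps)|I_z|.
\]
A component that avoids the bag lies in one $V_y$. Its gain is at most zero, by Option 1 at $y$.

Consider a component that meets the bag. If it meets $V_y$, then by connectivity some member meets both $V_y$ and the bag, and hence the adhesion set. The members meeting $V_y$ form a clique, so the members meeting the bag are connected among themselves. The footprint of the component is thus connected, and the component is a candidate if its gain is positive.

These candidates have disjoint footprints and total gain at most $|I_z|$. By Lemma~\ref{lem:surface}, Option 2 loses at most $\eps|I_z|+O(1)$ against them. The additive constant does not depend on $C_2$, so it is at most $\eps|I_z|$ for large $C_2$. This proves \eqref{eq:marked}.
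\end{proof}

\section{A Sample of Applications}\label{sec:app}

\subsection{Curves and polygons}

Subdividing the plane along a family of polygons or polygonal curves represents them as regions of a planar graph of polynomial size. So Theorem~\ref{thm:planar} improves the scheme of~\cite{AHW19}, and extends the running time of~\cite{CE16}, up to the power of $\log\log N$, to weights and arbitrary shapes.

\begin{corollary}
For fixed $\eps>0$, a $(1-\eps)$-approximate maximum weight independent set of polygons or polygonal curves with $N$ vertices in total can be found in randomized time $N^{O((\log\log N)^{21})}$.
\end{corollary}

\subsection{Scattered sets and induced matchings}

A vertex set is \emph{$\rho$-independent} if its pairwise distances are at least $\rho$. For induced-minor-free graphs, \cite{FKLL26} computes in time $2^{\tilde O(\sqrt n)}$ a $(\rho-2)$-independent set at least as heavy as the best $\rho$-independent set. For region intersection graphs and even $\rho$, we keep the distance and approximate the size in much less time.

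\begin{corollary}
Fix $t$ and $\eps>0$. Let $G$ be given as a region intersection graph over a $K_t$-minor-free host, with input size $N$. In randomized time $N^{O((\log\log N)^{21})}$, one can find a $(1-\eps)$-approximate largest $\rho$-independent set of $G$ for any even $\rho\ge2$, and a $(1-\eps)$-approximate largest induced matching of $G$.
\end{corollary}
\begin{proof}
For the first problem, represent a vertex by the union of the regions at distance at most $\rho/2-1$ from it in $G$. Two such unions are disjoint exactly when the vertices are at distance at least $\rho$. For the second, represent an edge by the union of the regions of its ends. In both cases, apply Theorem~\ref{thm:main}.
\end{proof}

\end{document}
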